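# Quasi-probability Decompositions and Circuits that Leak a Constant Fraction of Every Wire

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *noisy leakage model*, an adversary observes every wire of an arithmetic circuit over $\mathbb F_q$ through a noisy channel, and one wants to compile the circuit so that these observations hide its input. Known compilers for this model need each observation to be statistically close to useless. In terms of mutual information, they tolerate a small fraction of one bit per wire.

We construct a compiler that tolerates $c\log q$ bits per wire, for an absolute constant $c>0$, over every sufficiently large finite field. This is optimal up to the value of $c$. The compiled circuit uses only ordinary field gates, and has no leak-free components other than the input encoder and the output decoder. If each wire leaks an arbitrary function with $c\log q$ output bits, a constant size overhead suffices.

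The proof is Fourier-analytic, and borrows the viewpoint of the *quasi-probability method*, which Rubinstein brought from quantum error mitigation to classical channels. We write a leaking refresh gadget as a quasi-probability mixture of leak-free refresh gadgets whose shares are observed one at a time, and we compose these mixtures across the circuit.

## 1 Introduction

### 1.1 The Noisy Leakage Problem

A device that computes on secret data emits physical signals correlated with its intermediate values. The standard countermeasure, *masking*, splits each value into random shares and computes on the shares [ISW03]. Prouff and Rivain [PR13] proposed to analyze masking in the noisy leakage model. In the version considered here, the value on each wire passes through its own channel, and the adversary receives all the outputs. The basic question is how informative these channels may be.

Noise is usually measured by the statistical distance $\delta$ between $(X,Y)$ and an independent pair with the same marginals, where $X$ is a uniform field element and $Y$ is its leakage. Duc, Dziembowski and Faust [DDF14] reduced such leakage to *random probing*, in which each wire is revealed with probability $\varepsilon=q\delta$. Béguinot et al. [BCGR24] found the optimal wire-by-wire form of this reduction. The factor $q$ can be avoided using leak-free refresh gadgets [DFS15, MS23]. Brian, Dziembowski and Faust [BDF24] gave a compiler with $\delta\approx\varepsilon^2$ and no such gadgets; see [BM25] for a discrepancy in the intermediate model that they use.

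All of these results need $\delta$ to be small. A single balanced bit leaked without noise already has $\delta=1/2$. Dziembowski, Faust and Skórski [DFS16] showed that a *single encoding* over a prime field survives much weaker noise. To our knowledge, it has remained open whether a whole computation can be protected against all channels that leak even one bit of mutual information per wire. We show that over large fields it can, with a constant fraction of each wire in place of one bit.

**Theorem 1.1 (Main Result).** *There is an absolute constant $c>0$ with the following property. Let $C$ be a circuit over any finite field $\mathbb F_q$, and let $\kappa\ge1$. For some $S=|C|(\kappa+\log|C|)^{O(1)}$, one can compile $C$ into a circuit of size $O(S+\log q)$ that is correct with probability $1-O(S/q)$. If every wire of this circuit leaks at most $c\log q$ bits of mutual information, then the leakages on any two inputs are at statistical distance at most $2^{-\kappa}+O(Sq^{-c})$.*

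A channel leaking $\log q$ bits can reveal its wire, so the tolerance is optimal up to the constant. The hypothesis also covers channels with small constant $\delta$, since these leak at most $\delta\log q+1$ bits.

**Remark 1.** The error is $O(2^{-\kappa})$ once $\log q$ is a large enough multiple of $\kappa+\log|C|$. The theorem gives nothing for small fields, and our $c$ is far too small for practice. We treat one execution, with channels fixed in advance and with a leak-free encoder and decoder. All big-O constants are absolute.

**Noise-Free Leakage.** If the leakage has bounded length, the overhead can be made constant. An example is the exact Hamming weight of a sufficiently long word.

**Theorem 1.2 (Constant Overhead).** *There is an absolute constant $c>0$ such that every circuit $C$ over $\mathbb F_q$ can be compiled into a circuit of size $O(|C|+\log q)$, correct with probability $1-O(|C|/q)$, with the following property. If every channel has at most $q^c$ possible outputs, then the leakages on any two inputs are at statistical distance $O(|C|q^{-c})$.*

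Bounded-length leakage has also been studied in models where entire subcomputations leak [DF12, GR12]; see also the recent compiler in [DF26]. We do not claim that Theorem 1.2 is beyond the reach of those techniques. Theorem 1.1 must also handle channels that reveal a constant fraction of the wires outright.

### 1.2 Error Mitigation and the Quasi-probability Method

The quasi-probability (QP) method [TBG17] writes an inconvenient operation as a linear combination of convenient ones, with weights that need not be positive. Rubinstein [Rub24] gave a classical version, and used its composability to invert insertion and deletion channels. We borrow its viewpoint and terminology for a Fourier expansion of the likelihood of a leakage transcript, which has complex weights. As in randomized compiling [WE16], we first randomize the computation to make the noise easier to decompose.

Throughout, $\psi$ is a fixed nontrivial additive character of $\mathbb F=\mathbb F_q$, and $\widehat f(\xi)=\mathbb E_x f(x)\psi(-\xi x)$.

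**Example 1: A Single Encoding.** Let $v=a_1+\dots+a_6$. In characteristic two, the first bits of the shares reveal the first bit of $v$. Suppose instead that the wires carry $\lambda_ia_i$, for public random *scales* $\lambda_i\neq0$. If the observation of wire $i$ has likelihood function $\varphi_i$, then the total likelihood is
$$\sum_\xi\psi(\xi v)\prod_i\widehat\varphi_i(\xi/\lambda_i).$$
By Parseval's identity, the terms with $\xi\ne0$ are small for most scales. This is the idea of inner-product masking [DF12, BFG15], analyzed as in the work on local leakage resilience [BDIR18, MPSW21].

**Example 2: Changing Scale.** To compute, we must multiply a wire carrying $\lambda x$ by $\lambda'/\lambda$, and both the old and the new wire leak. Their likelihoods cannot be analyzed separately. For example, a nontrivial multiplicative character $\chi$ has no large Fourier coefficient, yet $\chi(\lambda x)\overline{\chi(\lambda'x)}$ is constant for $x\ne0$. We prove that the large frequencies of any such product have the form $\alpha\lambda+\beta\lambda'$, with $(\alpha,\beta)$ in a short list that does not depend on the scales. Our QP decomposition is indexed by these lists.

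**The Overhead.** Each gadget has a QP norm of $q^{\Theta(1)}$, and we cannot afford to multiply these norms over the whole circuit. However, each decomposition as a whole is close to a true channel. We therefore pay its norm only next to a gate that we are modifying, where Example 1 supplies a larger saving.

### 1.3 Organization of the Paper

Section 2 states our reduction to random probing and presents the compiler. Section 3 defines the QP decompositions that we need. Section 4 shows that they compose, and then constructs them. Section 5 deduces Theorem 1.1.

## 2 Noisy Leakage and Random Probing

### 2.1 Overview of the Two Models

A circuit is an acyclic network of input, output, constant, random, copy, $+$, $-$ and $\times$ gates. Each wire joins two gates, a copy gate has two outputs, and $|C|$ counts gates and wires. A randomized encoder maps the secret input to the values of the input gates, and a decoder reads the output gates. Logarithms are in base 2.

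**Definition 1 (Noisy Leakage).** A channel $W$ on $\mathbb F$ *leaks at most $\mu$ bits* if $I(X;W(X))\le\mu$ for uniform $X$. Given one channel per wire, the *leakage* is the tuple of their outputs, generated with independent noise. The circuit is *$\eta$-secure* if the leakages on any two secret inputs are at statistical distance at most $\eta$.

We take the output alphabets to be finite. Our mutual information bounds do not depend on their sizes, so continuous outputs follow by quantization.

**Definition 2 (Random Probing).** A set of wires is *safe* if the joint distribution of its values does not depend on the secret input. An *$\varepsilon$-random set* contains each wire independently with probability $\varepsilon$. A circuit is *$(\varepsilon,\eta)$-probing secure* if an $\varepsilon$-random set is safe with probability at least $1-\eta$.

This is security by simulation with abort, as in [AIS18, BCPRT20]. Subsets of safe sets are safe, so the following coupling will be useful.

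**Claim 2.1.** *Consider groups of at most $r$ wires, with each wire in at most $\ell$ groups. Suppose the groups are triggered in some order, each with conditional probability at most $(\varepsilon/\ell)^r$ given the past. Then the union of the triggered groups can be coupled to lie inside an $\varepsilon$-random set.*

*Proof.* Toss an independent coin of bias $\varepsilon/\ell$ for each pair consisting of a group and one of its wires. We can couple sequentially so that a group is triggered only if all its coins are heads. Each wire has a head independently, with probability at most $\varepsilon$. ∎

### 2.2 The Reduction

Our main technical theorem concerns the circuit $\widehat C$ produced by Algorithm 2 below.

**Theorem 2.2 (Reduction to Random Probing).** *There is an absolute constant $c>0$ such that the following holds. Let $C$ be $(\varepsilon,\eta)$-probing secure. If every wire of $\widehat C$ leaks at most $\mu$ bits, where $\mu+1\le c\,\varepsilon^6\log q$, then $\widehat C$ is $\big(\eta+O(|C|q^{-c})\big)$-secure.*

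A *sharing* of $v$ is a vector in $\mathbb F^6$ with sum $v$. A value $x$ is *held at scale* $\lambda$ if a wire carries $\pm\lambda x$. We *move* it to scale $\lambda'$ by multiplying by $\pm\lambda'/\lambda$. Values held at the same scale can be added and subtracted.

The refresh gadget, which we call a *link*, splits each incoming share in two and adds the halves at opposite points of a ring.

> **Algorithm 1: A Link**
>
> **Input:** Shares $u_1,\dots,u_n$, where $1\le n\le36$. Put $k=n+6$. The link has scales $\sigma_1,\dots,\sigma_k$ and $\lambda_1,\dots,\lambda_{2k}$, and $u_j$ is held at scale $\sigma_j$.
>
> 1. For $j\le n$, draw $z_j$ uniformly and compute $z_{j+k}=u_j-z_j$, at scale $\sigma_j$.
> 2. For $n<j\le k$, draw $z_j$ and $z_{j+k}$ uniformly at scale $\sigma_j$, except for $z_{2k}$.
> 3. Draw $t_0=t_{2k}$ uniformly at scale $\lambda_{2k}$.
> 4. For $p=1,\dots,2k-1$, move $t_{p-1}$ and $z_p$ to scale $\lambda_p$ and compute $t_p=t_{p-1}+z_p$.
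> 5. Move $t_{2k-1}$ to scale $\lambda_{2k}$, compute $z_{2k}=t_{2k}-t_{2k-1}$, and move it to scale $\sigma_k$.
> 6. For $n<j\le k$, compute $u_j=z_j+z_{j+k}$ at scale $\sigma_j$.
>
> **Output:** The sharing $(-u_{n+1},\dots,-u_k)$.

We call each $j\in[k]$ a *terminal*. It has the *charge* $u_j$, and it *owns* the three scales $\sigma_j,\lambda_j,\lambda_{j+k}$. Ring indices are taken modulo $2k$, and terminal indices modulo $k$.

> **Algorithm 2: The Compiler**
>
> Replace each wire of $C$ by a link, with all scales independent and uniform in $\mathbb F^*$. Replace each gate by a *gadget*. A gadget receives sharings $a,b$ from its incoming links, if it has any. It passes on the following shares, each moved to the scale $\sigma_j$ of the terminal that receives it.
>
> - **Sum or difference:** the 12 shares $a_i$ and $\pm b_i$.
> - **Product:** the 36 shares $a_ib_{i'}$, each obtained by multiplying two wires.
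> - **Copy:** the sharing $a$, to both outgoing links.
> - **Random:** a sharing $a$ formed by six random gates, regarded as already held at the right scales.
> - **Input:** a uniform sharing $a$, supplied at the right scales by the encoder, which draws these six scales.
> - **Constant:** the constant, as a single share.
> - **Output:** the sharing $a$ and its scales, to the decoder.

To implement the scales, we draw them from $\mathbb F$ and invert them all at once, using prefix products and a single $(q-2)$-th power. Thus $|\widehat C|=O(|C|+\log q)$. Some scale is zero with probability $O(|C|/q)$. We charge this event to both the correctness error and the security error, and assume from now on that it does not occur.

We give all the scales to the adversary. We may then ignore the wires that compute functions of the scales alone. Let $N$ be an absolute bound on the number of remaining wires in a link or gadget. The wires that hold charges belong to the gadgets.

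For a gate $g$, let $X_g$ denote its sharings $a$ or $(a,b)$. Let $v_g$ denote the values that they share. These are the values of the incoming wires of $g$ in $C$, or of its outgoing wire if $g$ is an input or random gate. For a constant gate, both are empty. Let $\nu_g(v_g)$ be the uniform distribution on sharings of $v_g$.

We record three properties of the construction.

**(P1)** Each wire of a link carries, up to sign, one of $\lambda_pt_p$, $\lambda_{p+1}t_p$, $\lambda_pz_p$, $\sigma_jz_j$ or $\sigma_jz_{j+k}$. Each of these is uniform given the scales and the input shares.

**(P2)** The charges of a link sum to zero. Given them, $t$ is uniform on
$$T(u)=\{t\in\mathbb F^{2k}:\ z_j+z_{j+k}=u_j\text{ for all }j\},\qquad\text{where } z_p=t_p-t_{p-1}.$$
Any $k+1$ cyclically consecutive coordinates parametrize $T(u)$, so they are independent and uniform.

**(P3)** Condition on the scales and on the values $v$ of all wires of $C$. Then the $X_g$ are independent, with distributions $\nu_g(v_g)$. Given also all the $X_g$, the links are independent.

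For (P2) and (P3), note that the random choices of a link parametrize all $t$ satisfying its $n$ input constraints. Its output is therefore a uniform sharing of the correct value, whatever its input shares are.

## 3 Setting Up the Decomposition

Let $C_0\ge1$ be the absolute constant of Lemma 4.2 below, and set
$$\theta=q^{-1/(1008C_0)},\qquad \gamma=q^{1/12}=\theta^{-84C_0},\qquad M=\theta^{-1/(16N)},\qquad \Delta=\theta^{1/8}.$$
We assume that $\theta\le1/2$ and $2|C|\Delta\le1$. Otherwise the security bounds of Theorems 1.2 and 2.2 are trivial.

### 3.1 Loud and Quiet Outcomes

Fix a reference distribution $P_w$ on the outputs of each channel $W_w$. An outcome $y$ on a wire with value $x$ is *loud* if $W_w(y\mid x)>MP_w(y)$, and *quiet* otherwise. We call links and gadgets *components*. A component is loud if one of its wires is.

If $W_w$ has at most $M$ outputs, we take $P_w$ to be uniform, and no outcome is loud.

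If $W_w$ leaks at most $\mu$ bits, we take $P_w$ to be its output distribution on a uniform input $X$. The random variable $\log\big(W_w(Y\mid X)/P_w(Y)\big)$ has mean at most $\mu$. Its negative part has mean at most $\max_{f>0}f\log(1/f)<1$. Markov's inequality gives
$$\Pr_{X\text{ uniform}}[\text{loud}]\le\frac{\mu+1}{\log M}.\tag{1}$$

For a fixed outcome $y_w$ in the support of $P_w$, define
$$\varphi_w(x)=\frac{W_w(y_w\mid x)}{MP_w(y_w)}\,\mathbf 1[\text{quiet}]\in[0,1].$$
Given the values $x_w$, a component with $N'\le N$ wires is quiet and leaks $y$ with probability $P(y)M^{N'}\prod_w\varphi_w(x_w)$, where $P=\bigotimes_wP_w$. For a link, we define the *normalized likelihood*
$$L_y(u)=\mathbb E_{t\in T(u)}\prod_w\varphi_w(x_w).$$

### 3.2 Quasi-probability Decomposition

We decompose $L_y$ into observations that each involve one share and the scales owned by its terminal.

**Definition 3 (Terminal Function).** A *terminal function* at $j$ is a complex function $A(u;\sigma_j,\lambda_j,\lambda_{j+k})$ with $|A|\le1$, such that for all $\tau\in\mathbb F^*$,
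$$A(u;\tau\sigma_j,\tau\lambda_j,\tau\lambda_{j+k})=A(\tau u;\sigma_j,\lambda_j,\lambda_{j+k}).$$

**Definition 4 (QP Decomposition).** A *QP decomposition of $L_y$ with norm $\gamma$ and error $\epsilon$* is an expression
$$\widetilde L_y(u)=\sum_{\alpha\in\mathcal A}\omega_\alpha\prod_{j=1}^kA_{\alpha,j}(u_j)$$
with the following properties:

- The set $\mathcal A$ has at most $\gamma$ elements and does not depend on the scales.
- Each $A_{\alpha,j}$ is a terminal function at $j$.
- The weights may depend on all the scales of the link, and $|\omega_\alpha|\le1$.
- The error satisfies $\mathbb E_{\text{scales}}\max_{u:\sum u_j=0}|L_y(u)-\widetilde L_y(u)|\le\epsilon$.

Each term describes a leak-free refresh whose input and output shares are observed separately. This is a quasi-probabilistic analogue of input-output separation [GPRV21]. Note that $\widetilde L_y(u)$ is defined even if the charges do not sum to zero, which no real execution can produce.

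### 3.3 Terminal Functions Do Not See the Secret

Let $\bar\nu_g$ be the uniform distribution on $X_g$ with no constraint on the sums.

**Claim 3.1.** *Let $g$ be a non-constant gate. Fix a function $\varphi_w:\mathbb F\to[0,1]$ for each wire of its gadget, and a terminal function for each terminal adjacent to the gadget. Let $\Phi(X_g)$ be the product of all these functions. Then*
$$\mathbb E_{\text{scales}}\max_{v_g}\big|\mathbb E_{\nu_g(v_g)}\Phi-\mathbb E_{\bar\nu_g}\Phi\big|\le 8/q.$$

*Proof.* Suppose that $X_g=(a,b)$; if there is only one sharing, omit $b$. Expand each sum constraint using $q\,\mathbf 1[x=0]=\sum_\xi\psi(\xi x)$. The maximum is then at most $\sum_{(\xi,\xi')\ne(0,0)}|Z(\xi,\xi')|$, where
$$Z(\xi,\xi')=\mathbb E_{\bar\nu_g}\Big[\Phi(a,b)\,\psi\Big(\xi\sum_i a_i+\xi'\sum_i b_i\Big)\Big].$$

By symmetry, we may assume that $\xi\ne0$. Every factor of $\Phi$ involves at most one $a_i$. For fixed $b$, we can therefore write $\Phi=\prod_{i=1}^6\Phi_i(a_i)$ with $|\Phi_i|\le1$.

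For each $i$, consider the adjacent terminals whose charge is $\pm a_i$ or some $a_ib_{i'}$. Multiply all the scales that they own by a uniform $\tau_i\in\mathbb F^*$, independently for each $i$. This preserves the distribution of the scales. By Algorithm 2 and Definition 3, its effect on $\Phi$ is to replace each $a_i$ by $\tau_ia_i$. Hence
$$\mathbb E_{\text{scales}}|Z(\xi,\xi')|\le\mathbb E_{\text{scales},\,b}\prod_{i=1}^6\mathbb E_{\tau_i}\big|\widehat\Phi_i(-\xi/\tau_i)\big|\le(q-1)^{-3},$$
by Cauchy–Schwarz and Parseval. Summing over $(\xi,\xi')$ gives at most $q^2/(q-1)^3\le8/q$. ∎

## 4 Quasi-probability Decomposition of a Leaking Link

This section proves Theorems 2.2 and 1.2. Both follow from the next lemma.

**Lemma 4.1.** *For every link and every outcome $y$, the function $L_y$ has a QP decomposition with norm $\gamma$ and error $254\,\theta$.*

### 4.1 Composing the Decompositions: Why Lemma 4.1 Suffices

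We use a case of Finner's inequality [Fin92]. If nonnegative functions $f_i$ depend on independent random variables, and each variable enters at most two of them, then $\mathbb E\prod_if_i\le\prod_i(\mathbb Ef_i^2)^{1/2}$.

*Proof of Theorems 2.2 and 1.2 using Lemma 4.1.* Put $m=|C|$. Fix a decomposition for every link and every outcome.

**Good Scales.** For a link $e$, let
$$D_e=M^N\,\mathbb E_{y\sim P}\max_{u:\sum u_j=0}|L_y(u)-\widetilde L_y(u)|.$$
Its mean over the scales is at most $254\,\theta^{1/2}$.

For a non-constant gate $g$, fix the outcomes $y$ of its gadget and of its adjacent links, of which there are at most three. Choosing one index $\alpha$ for each of these links determines a function $\Phi$ as in Claim 3.1. Let
$$\zeta_g(y)=M^{4N}\sum_{\text{choices}}\max_{v_g}\big|\mathbb E_{\nu_g(v_g)}\Phi-\mathbb E_{\bar\nu_g}\Phi\big|.$$
There are at most $\gamma^3$ choices, and the set of choices does not depend on the scales. Thus $\zeta_g\le2M^{4N}\gamma^3$ always, and Claim 3.1 gives
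$$\mathbb E_{\text{scales}}\,\zeta_g(y)^2\le16M^{8N}\gamma^6/q\le16\,\theta^{1/2}.$$

Call the scales *good* if $D_e\le\Delta$ for all $e$ and $\mathbb E_{y\sim P}\,\zeta_g^2\le\Delta^2$ for all $g$. By Markov's inequality, they are good with probability $1-O(m\Delta)$. For now, fix good scales and the values $v$ of the wires of $C$.

**The Quasi-probabilistic Execution.** For a set $E$ of components, let $R_E(y)$ be the probability that the leakage is $y$ and that the loud components are exactly $E$. By (P3), this is an expectation over independent $X_g\sim\nu_g(v_g)$ of a product with one factor for each component.

Call a gate *exposed* if it is constant, or if its gadget or an adjacent link belongs to $E$. We modify $R_E$ in two steps:

1. Replace $L_y$ by $\widetilde L_y$ in every quiet link. Call the result $R'_E$.
2. Then replace $\nu_g(v_g)$ by $\bar\nu_g$ at every unexposed gate. Call the result $Q_E$.

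Both ends of a loud link are exposed, so its charges still sum to zero and $Q_E$ is well defined. By construction, *$Q_E$ depends on $v$ only through the $v_g$ of the exposed gates.*

**The Cost of Step 1.** Regard loudness as part of the output of a component. For every $u$ with sum zero, step 1 changes the output distribution of a link $e$ by at most $D_e\le\Delta$ in $\ell_1$ norm. Therefore
$$\sum_E\|R_E-R'_E\|_1\le(1+\Delta)^m-1.\tag{2}$$

**The Cost of Step 2.** Write $\bar\nu_g=\nu_g+(\bar\nu_g-\nu_g)$ and expand. This gives $Q_E-R'_E=\sum_GT_{E,G}$, where $G$ ranges over the nonempty sets of unexposed gates. The term $T_{E,G}$ uses $\bar\nu_g-\nu_g$ at the gates of $G$, and $\nu_g$ elsewhere.

Fix $G$. We bound the sum of $\|T_{E,G}\|_1$ over all $E$ that leave $G$ unexposed. Expand the QP decompositions of the links adjacent to $G$, and of no other links. Integrating over $X_g$ for $g\in G$ produces one factor $\mathbb E_{\bar\nu_g}\Phi-\mathbb E_{\nu_g}\Phi$ for each such gate. Now take absolute values. Bound by 1 the weights $\omega_\alpha$, and also the terminal functions that face gates outside $G$.

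The remaining links have both ends outside $G$, so their charges sum to zero. For any fixed values of the remaining $X_g$, these links and the remaining gadgets have total $\ell_1$ mass at most $(1+\Delta)^m$, summed over their outcomes and loudness. We obtain
$$\sum_E\|T_{E,G}\|_1\le(1+\Delta)^m\,\mathbb E_{y\sim P}\prod_{g\in G}\zeta_g(y)\le(1+\Delta)^m\Delta^{|G|}.$$
The last step is Finner's inequality, since the outcome of each component enters at most two of the $\zeta_g$. Summing over $G\ne\emptyset$ and adding (2) gives
$$\sum_E\|R_E-Q_E\|_1\le(1+\Delta)^{2m}-1\le4m\Delta.\tag{3}$$

**Comparing Two Inputs.** Call $E$ *harmless* if the wires of $C$ that carry the $v_g$ of its exposed gates form a safe set. The scales are independent of $v$. So for harmless $E$, the average of $Q_E$ over $v$ is the same for every secret input. By (3), the leakages on two inputs are at statistical distance at most
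$$O(m\Delta)+\max_{\text{input}}\Pr[E\text{ is not harmless}],\tag{4}$$
where the probability refers to the real execution.

In the setting of Theorem 1.2, choose $c$ so that $q^c\le M$. Then $E$ is always empty, hence harmless, and the theorem follows.

For Theorem 2.2, form a *cell* from each gadget and its incoming links, and run the cells in topological order. Condition on the scales and on all earlier cells. Each wire of the current cell is then uniform, or a nonzero multiple of a product of two independent uniform elements. In both cases, it takes each value with probability at most $2/q$. By (1), the cell contains a loud wire with conditional probability at most
$$6N(\mu+1)/\log M\le(\varepsilon/4)^6,$$
provided that $c$ is small enough.

A loud cell exposes at most its own gate and the two predecessors of that gate. These involve at most six wires of $C$. A wire of $C$ is involved in this way in at most four cells: those of its two endpoints, and those of the successors of its head. By Claim 2.1, $E$ is harmless with probability at least $1-\eta$. Substituting into (4) proves Theorem 2.2. ∎

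### 4.2 Decomposing the Ring

**Proof Strategy.** We first discard the small Fourier coefficients on each edge of the ring. The remaining frequencies must sum to zero around the ring. The following lemma, proved in Section 4.3, forces them to cancel one scale at a time. The view of a refresh gadget as a flow in a graph is related to the leakage diagrams of [DFZ19].

**Lemma 4.2.** *There is an absolute constant $C_0\ge1$ such that the following holds whenever $0<\theta\le1/2$ and $q\ge\theta^{-C_0}$. For any $f,h:\mathbb F\to\mathbb C$ bounded by 1, there is a list $\Lambda\subseteq\mathbb F^2$ of size at most $\theta^{-C_0}$ such that, for all but $\theta q$ values of $\rho\in\mathbb F^*$, every $\xi$ with*
$$\big|\mathbb E_x f(x)h(\rho x)\psi(-\xi x)\big|\ge\theta$$
*equals $\alpha+\beta\rho$ for some $(\alpha,\beta)\in\Lambda$.*

*Proof of Lemma 4.1 using Lemma 4.2.* By (P1), we can group the factors of $L_y$ as
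$$L_y(u)=\mathbb E_{t\in T(u)}\prod_{p=1}^{2k}F_p(t_p)\prod_{j=1}^kH_j(z_j,z_{j+k}).$$
Here $F_p(x)=f_p(\lambda_px)h_p(\lambda_{p+1}x)$, where $f_p$ and $h_p$ do not depend on the scales. The factor $H_j(z,z')$ is a fixed function of $(\sigma_jz,\sigma_jz',\lambda_jz,\lambda_{j+k}z')$. All these functions take values in $[0,1]$.

**Discarding Small Frequencies.** Let $F_p^\flat$ be the part of the Fourier series of $F_p$ whose coefficients have modulus at least $\theta$. Then $\mathbb E|F_p^\flat|^2\le1$. We replace the $F_p$ by the $F_p^\flat$ one at a time, and show that each replacement costs at most $\theta$. This is a generalized von Neumann argument, as in [GT10].

Let $d,d'\in\mathbb F^{2k}$ be the indicator vectors of $\{p,\dots,p+k-1\}$ and $\{p-k+1,\dots,p\}$. Translation by either vector preserves $T(u)$. Among the $z$ variables, $d$ changes only those of terminal $p$, and $d'$ changes only those of terminal $p+1$.

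Let $V$ be the product of $H_{p+1}$ and the current ring factors at $p-k+1,\dots,p-1$. Let $U$ be the product of the other $H_j$ and the current ring factors at $p+1,\dots,p+k$. Then $U$ is invariant along $d'$, and $V$ is invariant along $d$. By the independence in (P2), both $\mathbb E|U|^2$ and $\mathbb E|V|^2$ are at most 1.

The cost of the replacement is
$$\big|\mathbb E_t\,\mathbb E_{r,r'\in\mathbb F}\,(F_p-F_p^\flat)(t_p+r+r')\,U(t+rd)\,V(t+r'd')\big|.$$
All Fourier coefficients of $F_p-F_p^\flat$ have modulus below $\theta$. By Parseval, the inner average has modulus at most
$$\theta\,\big(\mathbb E_r|U(t+rd)|^2\big)^{1/2}\big(\mathbb E_{r'}|V(t+r'd')|^2\big)^{1/2}.$$
Cauchy–Schwarz in $t$ bounds the cost by $\theta$. All the replacements together cost at most $2k\theta$, for every $u$ and all scales.

**The QP Set.** Let $\Lambda_p$ be the list that Lemma 4.2 gives for $f_p,h_p$. There are at most $\theta^{-2kC_0}\le\gamma$ ways to choose a pair $(\alpha_p,\beta_p)\in\Lambda_p$ for every $p$, since $k\le42$. Let $\mathcal A$ be the set of resulting vectors $\alpha=(\alpha_p)_p$. It does not depend on the scales.

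Call the scales *generic* if both of the following hold:

- For every $p$, each frequency of $F_p^\flat$ equals $\alpha_p\lambda_p+\beta_p\lambda_{p+1}$ for some $(\alpha_p,\beta_p)\in\Lambda_p$.
- For every choice of pairs, the equation $\sum_p(\alpha_p+\beta_{p-1})\lambda_p=0$ implies that $\alpha_p+\beta_{p-1}=0$ for all $p$.

Lemma 4.2 with $\rho=\lambda_{p+1}/\lambda_p$ shows that the first condition fails with probability at most $2k\cdot2\theta$. By a union bound, the second fails with probability at most $\gamma/(q-1)\le2\theta$. For non-generic scales we set all the weights to zero, which gives error at most 1.

**The Weights.** For generic scales, expand
$$\prod_pF_p^\flat(t_p)=\sum_\xi\Big(\prod_p\widehat F_p(\xi_p)\Big)\psi\Big(\sum_p\xi_pt_p\Big),$$
where $\xi_p$ ranges over the frequencies of $F_p^\flat$. Adding a constant to all the $t_p$ preserves $T(u)$ and every $z_p$. So only terms with $\sum_p\xi_p=0$ survive the expectation.

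For each surviving term, choose one representation $\xi_p=\alpha_p\lambda_p+\beta_p\lambda_{p+1}$. Genericity gives $\beta_p=-\alpha_{p+1}$. Thus $\alpha$ determines $\xi$, and
$$\sum_p\xi_pt_p=\sum_p\alpha_p\lambda_p(t_p-t_{p-1})=\sum_p\alpha_p\lambda_pz_p.$$
Put $\omega_\alpha=\prod_p\widehat F_p(\xi_p)$ for the chosen vectors $\alpha$, and $\omega_\alpha=0$ for the others. The variables $z_1,\dots,z_k$ are independent and uniform, so the term contributes $\omega_\alpha\prod_jA_{\alpha,j}(u_j)$, where
$$A_{\alpha,j}(u)=\mathbb E_z\,H_j(z,u-z)\,\psi\big(\alpha_j\lambda_jz+\alpha_{j+k}\lambda_{j+k}(u-z)\big).$$
The substitution $z\mapsto\tau z$ shows that this is a terminal function. The expected error is at most $2k\theta+4k\theta+2\theta\le254\,\theta$. ∎

### 4.3 The Large Frequencies of a Change of Scale

A *$K$-approximate group* is a finite symmetric set $H$ containing the identity, such that $H^2$ is covered by $K$ left translates of $H$. In particular, $|H^r|\le K^{r-1}|H|$. We need the following case of the non-commutative Balog–Szemerédi–Gowers theorem.

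**Theorem 4.3 (Tao [Tao08]).** *Let $B$ be a finite subset of a group, and let $K_0\ge2$. Suppose that $g_1^{-1}g_2=g_3^{-1}g_4$ has at least $|B|^3/K_0$ solutions in $B$. Then, for some $K\le K_0^{O(1)}$, there are a $K$-approximate group $H$ and an element $g_0$ with $|H|\le K|B|$ and $|B\cap Hg_0|\ge|B|/K$.*

We combine it with a standard commutator argument for growth in the affine group (see [Hel15]).

*Proof of Lemma 4.2.* Call a pair $(\rho,\xi)$ *heavy* if it satisfies the inequality in the lemma. Let $B$ be any set of at least $\theta q$ heavy pairs with distinct values of $\rho$. We first show that some line $\xi=\alpha+\beta\rho$ contains at least $|B|/K$ of them, where $K=\theta^{-O(1)}$.

Identify $(\rho,\xi)$ with the affine map $s\mapsto\rho s+\xi$, which has slope $\rho$. The formula
$$(\pi(\rho,\xi)h)(x)=\psi(-\xi x)h(\rho x)$$
defines a unitary representation of the affine group on $L^2(\mathbb F)$, with the uniform probability measure. Each $g\in B$ satisfies $|\langle\pi(g)h,\bar f\rangle|\ge\theta$. Summing with suitable phases and applying Cauchy–Schwarz gives
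$$\sum_{g,g'\in B}\big|\langle\pi(g^{-1}g')h,h\rangle\big|\ge\theta^2|B|^2.$$

So at least $\theta^2|B|^2/2$ pairs have $g^{-1}g'$ in the set
$$\Sigma=\{g:|\langle\pi(g)h,h\rangle|\ge\theta^2/2\}.$$
Parseval's identity, applied for each slope, gives $|\Sigma|\le4\theta^{-4}q$. By Cauchy–Schwarz, the number of solutions of $g_1^{-1}g_2=g_3^{-1}g_4$ in $B$ is at least
$$\frac{\theta^8|B|^4}{16q}\ge\frac{\theta^9|B|^3}{16}.$$
Take $H$ and $g_0$ from Theorem 4.3, with $K=\theta^{-O(1)}$. The elements of $H$ have at least $|B|/K$ distinct slopes.

Suppose that two elements of $H$ do not commute. Their commutator is a nontrivial translation in $H^4$. Conjugating it by $H$ gives at least $|B|/K$ translations in $H^6$. Multiplying these by elements of $H$ with distinct slopes gives
$$(|B|/K)^2\le|H^7|\le K^7|B|.$$
Hence $\theta q\le|B|\le K^9$, which is false if $C_0$ is large enough.

So the elements of $H$ commute. Since $|B|/K\ge2$, one of them has slope different from 1. It has a unique fixed point $s_0$, which all of $H$ must then fix. Every $(\rho,\xi)\in B\cap Hg_0$ therefore satisfies $\rho\,g_0^{-1}(s_0)+\xi=s_0$. This is the required line.

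By Parseval, there are at most $\theta^{-2}q$ heavy pairs in total. As long as the heavy pairs not yet covered involve at least $\theta q$ values of $\rho$, choose one pair for each value and add the resulting line to $\Lambda$. Each line covers at least $\theta q/K$ new pairs. The process stops after at most $K\theta^{-3}\le\theta^{-C_0}$ steps. ∎

## 5 Protecting an Arbitrary Circuit

To deduce Theorem 1.1, we need circuits that tolerate random probing at a constant rate. These come from the expansion technique of [AIS18, BCPRT20], applied to the gadgets of [ISW03]. We include the argument to confirm that the rate does not depend on the field.

**Lemma 5.1.** *There is an absolute constant $\varepsilon_0>0$ such that every circuit $C$ can be compiled into an $(\varepsilon_0,2^{-\kappa})$-probing secure circuit of size $|C|(\kappa+\log|C|)^{O(1)}$.*

*Proof.* We first describe one level of masking, with 21 additive shares. Sums, differences and copies act share by share. A constant is padded with zeros. A random gate becomes 21 random gates, and the encoder shares each input uniformly. A product draws a uniform $r_{ij}$ for each $i<j$ and computes
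$$z_{ij}=r_{ij},\qquad z_{ji}=(a_ib_j-r_{ij})+a_jb_i,\qquad c_i=a_ib_i+\sum_{j\ne i}z_{ij}.$$
Each resulting sharing $c$ is then refreshed, by adding a fresh uniform $r'_{ij}$ to share $i$ and subtracting it from share $j$, for every $i<j$.

A gate's gadget and its refreshes form a *block*, which has at most $n_0=O(1)$ wires. Give the label $\{i\}$ to share $i$ and to the partial sums that compute it. Give each other wire the label $\{i,j\}$ of the pair of indices that it involves.

Fix a set of probed wires. Call a block *bad* if it contains at least six of them, and *good* otherwise. For a good block, let $I$ be the union of the labels of its probes, so that $|I|\le10$. We claim that, conditioned on the values in $C$, the distribution of the probed values depends only on the wires of $C$ adjacent to bad gates.

We process the blocks in order and keep a record. For a bad block, record every wire. For a good block, record the wires with labels contained in $I$. Also record, for each of its outputs, all the shares if the consuming block is bad, and the shares in the consumer's set $I'$ if it is good. We check that the distribution of each new entry, given the whole past, is determined by the earlier record and the values adjacent to bad gates.

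For a bad block, the input sharings are already recorded. If it is an input or random block, its value is given.

For a good block, the gadget wires with labels in $I$, which include $c_I$, have a distribution determined by the recorded shares $a_I,b_I$. In a product, this holds because each $z_{ij}$ with $i\in I$ and $j\notin I$ is masked by its own random element, which enters the recorded gadget wires in no other way. In an input or random block, these wires are uniform.

The refresh wires with labels in $I$ are functions of $c_I$ and of the $r'_{ij}$ with an index in $I$. Given these, the outputs outside $I$ are uniform subject to the sharing having the correct sum. If the consumer is bad, that sum is given. If it is good, then $|I\cup I'|<21$, so the additional recorded shares are uniform. This proves the claim.

Under $\varepsilon$-random probing, blocks are bad independently, each with probability at most $(n_0\varepsilon)^6$. A gate is adjacent to at most three wires, and a wire to two gates. By Claim 2.1, the masked circuit is $(\varepsilon,\eta)$-probing secure whenever $C$ is $(2n_0^2\varepsilon^2,\eta)$-probing secure.

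Take $\varepsilon_0=1/(4n_0^2)$ and apply $\ell$ levels of masking. The probing rate required of the original circuit is then at most $2^{-2^\ell}$. If $2^\ell\ge\kappa+\log|C|$, a set drawn at this rate is empty, and hence safe, with probability at least $1-2^{-\kappa}$. The size grows by a factor of $2^{O(\ell)}$. ∎

*Proof of Theorem 1.1.* Apply Lemma 5.1 to obtain a circuit of size $S$, and then apply Algorithm 2. Let $c_1$ be the constant of Theorem 2.2, and put $c=c_1\varepsilon_0^6/2$. If $c\log q\ge1$, then $\mu=c\log q$ satisfies the hypothesis of Theorem 2.2, which gives the claimed bound. Otherwise $q$ is bounded by an absolute constant, and the bound is trivial. ∎

## 6 Discussion

Over large fields, the amount of information that every wire of a protected circuit may leak is $\Theta(\log q)$. Earlier reductions either lost a factor of the field size or aimed to be independent of it. Here a larger field increases the tolerance.

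The decomposition of Lemma 4.1 lets us evaluate a refresh gadget on inputs and outputs that share different values. Once this is possible, the secret can be removed from each gate separately, even though the intermediate objects in the proof describe no real execution.

Three extensions remain open. The first is to remove the error term $Sq^{-c}$, which would give the same tolerance over a fixed field. The second is to let the two operands of a gate leak jointly, which breaks the factorization used in Section 4.2. The third is to obtain a value of $c$ large enough to matter at practical word sizes.
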